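\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{subsection}

\newcommand{\FF}{\mathbf{F}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Brk}{Brk}

\begin{document}

\title[Polynomials with few values]{An inverse theorem for polynomials with few values, uniform in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integer polynomial which takes at most $P^K$ values on $\{0,\ldots,P-1\}^n$, for infinitely many $P$, is a polynomial in boundedly many forms of degree at most $K$. The bound depends only on $K$, and not on the degree or the number of variables. The theorem extends to polynomial maps and to subsets of density $P^{-\gamma}$ with $\gamma<1$. For all other polynomials we obtain, after deleting a sparse set of points, an essentially optimal mean value estimate for incomplete exponential sums with moduli up to $P^K$. The proof combines an iterated larger sieve with a structure theorem for polynomial maps whose restrictions to lines vary in a family of small dimension.
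\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Write $x=x_1,\ldots,x_n$ and $[P]=\{0,\ldots,P-1\}$, and let $f\in\ZZ[x]$. There is an obvious way for the value set $f([P]^n)$ to be small. If
\begin{equation}\label{composite}
 f=G(h_1,\ldots,h_s)
\end{equation}
for a polynomial $G$ and integral forms $h_i$ of degrees $d_i$, then $f$ takes $O(P^{d_1+\cdots+d_s})$ values on $[P]^n$, however large $n$ and $\deg G$ may be.

We show that this is the only way. For every $K\geq 1$ there is an integer $M$ such that any $f$ satisfying
\[ \#f([P]^n)\leq P^K \]
for infinitely many $P$ has a representation~\eqref{composite} with $s\leq M$ and with all $d_i\leq K$. The number $M$ depends on $K$ alone, and nothing is assumed about the singularities of $f$.

\subsection{} The background to this question is Igusa's programme~\cite{igusa} for studying the integers represented by a polynomial of high degree. Its local part concerns the complete sums
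\[ S_f(p,m)=p^{-mn}\sum_{x\in[p^m]^n}\psi\big(f(x)/p^m\big),\qquad \psi(\alpha)=\exp(2\pi\mathbf{i}\alpha). \]
For $f$ non-degenerate with respect to its Newton polyhedron, Castryck and Nguyen~\cite{castrycknguyen} bounded these sums uniformly for large $p$ and $m\geq2$, with an exponent that is read off from the polyhedron. Cluckers, Musta\c{t}\u{a} and Nguyen~\cite{cmn} treated arbitrary $f$, with the log canonical threshold as exponent. If $f$ has degree $d\geq2$ and the critical locus of its leading form has codimension $c$, then Cluckers and Nguyen~\cite{cluckersnguyen} predict the exponent $c/d$, and Nguyen~\cite{nguyen} obtained $c/(2d-2)$.

The global part involves sums over $[P]^n$ to moduli much larger than $P$, and here the degree is a more serious obstacle. Birch's theorem~\cite{birch} requires $c>(d-1)2^d$. Schmidt's regularization process~\cite{schmidt} applies to every $f$ and leads to a representation~\eqref{composite}, but with a bound on $s$ that grows very rapidly with $d$. The usual estimates that remain valid as $d\to\infty$ give a bounded saving in the number of points on a fiber of $f$. Under suitable hypotheses, dimension growth saves two powers of $P$ (see~\cite{ccdn}), and the $q$-analogue of van der Corput's method saves almost three~\cite{heathbrown} or almost four~\cite{marmon} when $n$ is large.

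Our result treats every saving $K$ and describes the exceptions, for all $n$ and $d$ at once. We do not know of an earlier statement of this kind. It has two limitations. It counts values without deciding which integers occur, so it yields neither a local-global principle nor Igusa's conjecture on $S_f(p,m)$. Also, $M$ comes from a recursion and we give no useful estimate for it.

\subsection{} In its general form the theorem applies to polynomial maps and to sparse subsets of the box.

\begin{theorem}\label{maintheorem}
For all real numbers $K\geq1$ and $0\leq\gamma<1$ there is an integer $M=M(K,\gamma)$ with the following property. Let $f=(f_1,\ldots,f_r)\in\ZZ[x]^r$, where $n$, $r$ and the degrees are arbitrary. Suppose that for infinitely many $P$ there is a set $A\subseteq[P]^n$ with
\begin{equation}\label{hypothesis}
 \#A\geq P^{n-\gamma-o(1)}\qquad\text{and}\qquad \#f(A)\leq P^{K+o(1)}.
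\end{equation}
Then $f_1,\ldots,f_r\in\QQ[h_1,\ldots,h_s]$ for a regular sequence of $s\leq M$ forms $h_i\in\ZZ[x]$ of degree at most $K+\gamma$.
\end{theorem}

The range of $\gamma$ cannot be extended, because $x_1g(x)$ is constant on $P^{n-1}$ points for any $g$. The degree bound is attained by $x_1^k+\cdots+x_n^k$. This form takes $O(P^k)$ values, and it is not a polynomial in fewer than $n$ forms of degree less than $k$, since it would be singular at their common zeros.

\subsection{} The algebraic half of the proof can be stated separately. For $b\in\CC^n$ consider the map
\[ a\longmapsto f(a+tb)\in\CC[t]^r, \]
which records the restrictions of $f$ to the lines of direction $b$. We call the dimension of its image, for general $b$, the \emph{variation} $v(f)$. In the situation of~\eqref{composite} one has $v(f)\leq d_1+\cdots+d_s$. The following theorem is a converse. The rank of a tuple of forms is defined in Section~\ref{ranks}.

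\begin{theorem}\label{structure}
For every integer $v\geq1$ and every function $R:\ZZ_{\geq0}\to\RR_{>0}$ there is an integer $M$ with the following property. If $f\in\QQ[x]^r$ satisfies $v(f)\leq v$, then $f_1,\ldots,f_r\in\QQ[h_1,\ldots,h_s]$, where $s\leq M$ and $h_1,\ldots,h_s$ is a regular sequence of integral forms of degree at most $v^2+1$ which has rank at least $R(s)$.
\end{theorem}

The conclusion is that of the small subalgebra theorem of Ananyan and Hochster~\cite[Thm.\,B]{ah}, which assumes bounds on $r$ and on the degrees of the $f_j$. Here a bound on $v(f)$ replaces both. In particular Theorem~\ref{maintheorem} has a consequence in the style of Stillman's conjecture: under~\eqref{hypothesis}, the ideal $(f_1,\ldots,f_r)\subseteq\QQ[x]$ has projective dimension at most $M(K,\gamma)$. Indeed $\QQ[x]$ is free over the polynomial ring $\QQ[h_1,\ldots,h_s]$, to which Hilbert's syzygy theorem applies.

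In Section~\ref{sect:reduction} we deduce Theorem~\ref{maintheorem} from Theorem~\ref{structure}. The main step is to show that~\eqref{hypothesis} bounds $v(f)$. For this we apply the idea of Gallagher's larger sieve~\cite{gallagher} to the successive divided differences of $f$ along a line. We phrase the argument in terms of entropy; see~\cite{croot} for a different use of entropy in a sieve. The degree bound $K+\gamma$ then comes from an estimate for incomplete sums modulo $p^m$, obtained by differencing in the manner of~\cite{birch,heathbrown}.

Theorem~\ref{structure} is proved in Section~\ref{sect:structure}. The Grauert--M\"ulich theorem places the $df_j$ in the span of a few differential forms of small degree, and we then replace these by exact forms. Patel, Riedl and Tseng~\cite{prt} used the Grauert--M\"ulich theorem earlier, in a related way, to study the variation of linear sections of hypersurfaces.

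\subsection{} We give two applications, proved in Section~\ref{sect:applications}. The first concerns exponential sums whose modulus may exceed the side of the box by any fixed power.

\begin{corollary}\label{meanvalue}
Let $k\geq1$ be an integer and let $0<\varepsilon<1$. Suppose that $f\in\ZZ[x]$ is not a polynomial in at most $M(k,1-\varepsilon)$ integral forms of degree at most $k$. Then for every large $P$ there is a set $B\subseteq[P]^n$, omitting at most $P^{n-1+\varepsilon}$ points, which meets each fiber of $f$ in at most $P^{n-k}$ points and satisfies
\[ \sum_{N\leq P^k}\frac1N\sum_{a\bmod N}\Big|\,P^{-n}\sum_{x\in B}\psi\big(af(x)/N\big)\Big|^2\ll_{f,\varepsilon}P^{\varepsilon}. \]
\end{corollary}

The terms with $a=0$ already contribute about $k\log P$. The deletion of points is necessary for $k>2$ and small $\varepsilon$, as the example $x_1g(x)$ shows again.

For non-singular forms the recursion can be avoided, and the bounds become polynomial in $K$.

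\begin{corollary}\label{nonsingular}
Let $K\geq1$ and let $f\in\ZZ[x]$ be a non-singular form of degree $d>K^4+1$ in $n>K^2$ variables. Then $\#f([P]^n)\geq P^K$ for all large $P$.
\end{corollary}

\section{Ranks of forms and the invariant $v$}

\subsection{}\label{conventions} Implied constants and the rate of convergence in $o(1)$ may depend on all the data that are fixed as $P$ or $p$ tends to infinity. When we call a quantity bounded, we say what the bound depends on.

We use the following form of the Schwartz--Zippel lemma, which follows from B\'ezout's theorem by fixing one coordinate at a time. Let $V\subseteq\AA^N$ be defined over some field by equations of degree at most $D$, and let $\xi_1,\ldots,\xi_N$ be independent random elements of that field, none of which takes a value with probability exceeding $1/Y\leq1$. Then
\begin{equation}\label{sz}
 \Pr(\xi\in V)\ll_{N,D}Y^{-\codim V}.
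\end{equation}

\subsection{}\label{ranks} The Birch rank $\Brk F$ of a form $F$ of degree at least $2$ is the codimension of its affine critical locus; thus $\Brk 0=0$. It is subadditive, because critical loci of forms are cones. If $F$ is a sum of $c$ products of forms of positive degree, then $\Brk F\leq2c$. We need the converse over $\QQ$.

\begin{theorem}[Baily, Lampert {\cite[Thm.\,1.4]{bl}}]\label{strength}
For each $k\geq2$ there is a constant $C_k$ such that every form $F$ of degree $k$ over $\QQ$, in any number of variables, can be written as $F=\sum_{l=1}^cG_lH_l$ with $c\leq C_k\Brk F$, where $G_l$ and $H_l$ are forms over $\QQ$ of degree less than $k$.
\end{theorem}

Let $R>0$. A tuple $h=(h_1,\ldots,h_s)$ of forms of positive degree has \emph{rank at least $R$} if its linear members are linearly independent and, for each $k\geq2$, every non-trivial linear combination of its members of degree $k$ has Birch rank at least $R$. The coefficients of the combination are taken in an algebraic closure of the ground field. This is a first-order condition. So if it holds for a tuple of integral forms, then it holds modulo every sufficiently large prime.

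\subsection{}\label{descent} The following termination principle will be used twice. Consider a finite list of objects with weights in $\{0,\ldots,D\}$. Suppose that it is modified repeatedly, where each step removes one object and inserts objects of strictly smaller weight, their number being bounded by a fixed function of the current length. Then the process stops, and the final length is bounded in terms of $D$, that function and the initial length. Indeed, the vector counting the objects of weight $D,D-1,\ldots,0$ decreases lexicographically and has finitely many possible successors, so K\"onig's lemma applies.

A first instance is Schmidt's regularization~\cite{schmidt}.

\begin{lemma}\label{regularize}
Let $R:\ZZ_{\geq0}\to\RR_{>0}$ be a function. Any $s_0$ forms in $\QQ[x]$ of degree at most $D$ lie in $\QQ[h_1,\ldots,h_s]$ for some tuple $h$ of integral forms of degree at most $D$ and rank at least $R(s)$, where $s$ is bounded in terms of $s_0$, $D$ and $R$.
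\end{lemma}

\begin{proof}
Start from the non-constant forms among the given ones, weighted by degree. Suppose that the current tuple has length $s$ and does not have rank at least $R(s)$. If its linear members are dependent, delete a redundant one. Otherwise some non-zero coefficient vector $\lambda$ over $\overline{\QQ}$ gives a combination of the members of degree $k\geq2$ with Birch rank less than $R(s)$. As in~\cite[\S2.2]{bl}, the span of the Galois conjugates of $\lambda$ is defined over $\QQ$ and is generated by at most $s$ of them. Hence some non-trivial rational combination $F$ has Birch rank at most $sR(s)$. Replace one of the forms occurring in $F$ by the factors $G_l,H_l$ from Theorem~\ref{strength}. The generated algebra can only grow, and the termination principle applies. Finally clear denominators.
\end{proof}

\begin{lemma}\label{closed}
There is a function $R_0(s,D)$ such that every tuple $h$ of $s$ forms in $\QQ[x]$ of degree at most $D$ and rank at least $R_0(s,D)$ is a regular sequence, and every $g\in\QQ[x]$ that is algebraic over $\QQ(h)$ belongs to $\QQ[h]$.
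\end{lemma}

\begin{proof}
By~\cite[Thm.\,A(b)]{ah} there is a number $c=c(s,D)$ with the following property. If the $h_i$ are linearly independent and no non-zero form in their $\CC$-span is a sum of $c$ products of forms of lower degree, then $h$ is a regular sequence and $\CC[x]/(h)$ is a domain. So we take $R_0=2c+1$.

For $z\in\CC^s$ the ring $\CC[x]/(h-z)$, filtered by degree, has associated graded ring $\CC[x]/(h)$. Hence all fibers of $h:\CC^n\to\CC^s$ are irreducible. On a general fiber $g$ takes finitely many values, so it is constant there. As the characteristic is zero, this gives $g\in\CC(h)$. Now $\CC[x]$ is a free $\CC[h]$-module with a basis containing $1$, so $g\in\CC[h]$. Since $g$ and $h$ have rational coefficients, $g\in\QQ[h]$.
\end{proof}

\subsection{} Let $J$ be the Jacobian matrix of $f\in\QQ[x]^r$. The differential of $a\mapsto f(a+tb)$ at $a$ has kernel
\[ W(a,b)=\bigcap_{t\in\CC}\ker J(a+tb)\subseteq\CC^n. \]
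So $v(f)$ is the largest codimension of $W(a,b)$, and it is attained for general $(a,b)$. It vanishes only if $f$ is constant.

\begin{lemma}\label{minor}
Let $v=v(f)\geq1$. There is a non-zero $b\in\ZZ^n$ such that the Jacobian matrix, with respect to $a$, of
\[ a\longmapsto\big(f(a+t_1b),\ldots,f(a+t_vb)\big) \]
has a $v\times v$ minor $\mu(a,t_1,\ldots,t_v)$ which is not the zero polynomial.
\end{lemma}

\begin{proof}
An intersection of subspaces that has codimension $v$ is already the intersection of at most $v$ of them. So some minor is non-zero as a polynomial in $a,b,t_1,\ldots,t_v$, and we specialize $b$.
\end{proof}

\section{Reduction to maps of small variation}\label{sect:reduction}

\subsection{} We write $H$ for Shannon entropy and use its standard properties~\cite[Ch.\,2]{cover}. All random variables take finitely many values. The next lemma says that the residue of a random vector modulo a random integer reveals a definite proportion of its entropy.

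\begin{lemma}\label{sieve}
Let $U$ be a random element of a set $S\subseteq\ZZ^r$ with $\#S\leq N$. Suppose that the difference of two distinct elements of $S$ is always divisible by at most $\Delta$ integers. Let $q$ be a random non-zero integer such that $\Pr(q=q_0\mid U)\leq1/T$ for all $q_0$. Then for every real $L\geq1$ we have
\[ H(U\mid q,\,U\bmod q)\leq\Big(1-\frac1L\Big)H(U)+\log(1+\Delta)+\frac1L\log\Big(1+\frac{N}{T^L}\Big). \]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $U$ and put $z=1/\nu(U)\geq1$. Compare the conditional law of $U$, given $q$ and $U\bmod q$, with the normalized restriction of $\nu$ to that residue class. Gibbs' inequality gives
\[ H(U\mid q,\,U\bmod q)\leq\EE\log\frac{\nu(U+q\ZZ^r)}{\nu(U)}. \]
Given $U$, any other element of $S$ lies in $U+q\ZZ^r$ with probability at most $\Delta/T$. So the conditional expectation of the numerator is at most $\nu(U)+\Delta/T$, and by Jensen's inequality the right-hand side is at most $\EE\log(1+\Delta z/T)$. Now
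\[ 1+\frac{\Delta z}{T}\leq(1+\Delta)\max\Big\{1,\frac zT\Big\}\leq(1+\Delta)\,z^{1-1/L}\Big(1+\frac{z}{T^L}\Big)^{1/L}. \]
Since $\EE\log z=H(U)$ and $\EE z\leq N$, another use of Jensen's inequality finishes the proof.
\end{proof}

\subsection{} We apply this to the values of $f$ at random points on a random line. Each new value carries a fixed proportion less information than the previous one. The total is therefore bounded by a geometric series, and the degree of $f$ enters only in the error term.

\begin{proposition}\label{smallvariation}
Under the hypotheses of Theorem~\ref{maintheorem} we have
\[ v(f)\leq\frac{K^2}{(1-\gamma)^2}+\frac{\gamma}{1-\gamma}. \]
\end{proposition}

\begin{proof}
Put $\tau=1-\gamma$ and $v=v(f)$, and let $d$ be the largest degree of the $f_j$. We may assume that $v\geq1$. Fix $b$ and $\mu$ as in Lemma~\ref{minor}. Only $O(P^{n-1})$ points $a\in[P]^n$ make $\mu(a,\cdot)$ identically zero. Since $\gamma<1$, we can delete them from $A$ without affecting~\eqref{hypothesis}.

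The box meets $O(P^{n-1})$ cosets of $\ZZ b$. So there is an integer $T\geq P^{\tau-o(1)}$ such that the cosets containing at least $2T$ points of $A$ account for at least half of $A$. Call this part $A'$. For each $a\in A'$ choose a set $\cT_a$ of $2T$ integers $t$ with $a+tb\in A$; these satisfy $|t|<P$.

Choose $a\in A'$ uniformly at random, and then a uniformly random tuple $\mathbf{t}=(t_1,\ldots,t_v)$ of distinct elements of $\cT_a$. Put
\[ g(t)=f(a+tb),\qquad Z_j=\big(t_j,g(t_j)\big),\qquad Z=(Z_1,\ldots,Z_v), \]
and define
\[ H_j=H\big(g(t_j)\mid t_j,Z_1,\ldots,Z_{j-1}\big). \]
The law of $Z$ is invariant under permutations of the indices. We estimate $\sum_jH_j$ from both sides.

For the lower bound, note that
\[ H(a,\mathbf{t})\geq(n-\gamma+v\tau-o(1))\log P. \]
The event $\mu(a,\mathbf{t})=0$ has probability $O(1/T)$. Outside this event, $Z$ leaves at most $d^vP^{n-v}$ possibilities for $a$. Indeed, once the $n-v$ coordinates that do not index columns of the minor are fixed, the others form a simple solution of $v$ equations of degree at most $d$. As $Z$ determines $\mathbf{t}$, we obtain $H(a,\mathbf{t}\mid Z)\leq(n-v+o(1))\log P$. The chain rule gives $H(Z)\leq v\log(2P)+\sum_jH_j$. Together these estimates show that
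\begin{equation}\label{lower}
 H_1+\cdots+H_v\geq(v\tau-\gamma-o(1))\log P.
\end{equation}

For the upper bound we start from $H_1\leq\log\#f(A)\leq(K+o(1))\log P$. We claim that
\begin{equation}\label{contraction}
 H_{j+1}\leq\Big(1-\frac\tau K\Big)H_j+o(\log P)\qquad(1\leq j<v).
\end{equation}
Division by a monic polynomial gives
\[ g(t)=\rho(t)+(t-t_1)\cdots(t-t_{j-1})\,u(t),\qquad u\in\ZZ[t]^r,\quad\deg\rho<j-1, \]
where $\rho$ is determined by $Z_1,\ldots,Z_{j-1}$. Put
\[ \Xi=(Z_1,\ldots,Z_{j-1},t_j),\qquad U=u(t_j),\qquad q=t_{j+1}-t_j. \]
Given $\Xi$, the vectors $U$ and $g(t_j)$ determine each other. Hence $H_j=H(U\mid\Xi)$, and by exchanging the indices $j$ and $j+1$ we get $H_{j+1}=H(U\mid\Xi,Z_{j+1})$. The pair $(\Xi,Z_{j+1})$ determines $q$ and $u(t_{j+1})$, and $u(t_{j+1})\equiv U\bmod q$. Therefore
\[ H_{j+1}\leq H(U\mid\Xi,\,q,\,U\bmod q). \]
Now condition on a value of $\Xi$. Then $U$ takes at most $\#f(A)\leq P^{K+o(1)}$ values, all of size $P^{O(1)}$. By the divisor bound we may take $\Delta=P^{o(1)}$ in Lemma~\ref{sieve}. Even after conditioning on $a,t_1,\ldots,t_j$, which determine both $\Xi$ and $U$, the integer $q$ is uniform on $2T-j\geq T$ values. So the lemma applies with $L=K/\tau$, and its last two terms are $o(\log P)$ uniformly in $\Xi$. Averaging over $\Xi$ proves~\eqref{contraction}.

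It follows that $H_1+\cdots+H_v\leq(K^2/\tau+o(1))\log P$. Comparison with~\eqref{lower} gives $v\tau-\gamma\leq K^2/\tau$.
\end{proof}

\subsection{} Proposition~\ref{smallvariation} and Theorem~\ref{structure} already express $f$ through boundedly many forms of bounded degree. To lower the degrees to $K+\gamma$ we show that a tuple of high rank has small fibers. This rests on an estimate modulo prime powers.

\begin{lemma}\label{expsum}
Let $h$ be a tuple of integral forms of degrees $d_1,\ldots,d_s\leq D$ and rank at least $R$. Let $p$ be a sufficiently large prime and let $1\leq Y<p/2$ be an integer. Put
\[ X=u+p(y_1+\cdots+y_D), \]
where $u\in[p]^n$ and $y_1,\ldots,y_D\in\{-Y,\ldots,Y\}^n$ are uniform and independent. If $a_1,\ldots,a_s$ are integers such that the $a_i/p^{d_i}$ are not all integral, then
\[ \EE\,\psi\Big(\sum_{i=1}^s\frac{a_ih_i(X)}{p^{d_i}}\Big)\ll_{n,D}Y^{-R/2^{D-1}}. \]
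\end{lemma}

\begin{proof}
Denote the expectation by $S$. Let $p^m$, with $m\geq1$, be the least common denominator of the $a_i/p^{d_i}$. Write the phase as $\varphi(X)/p^m$ with $\varphi=\sum b_ih_i$. Some $b_i$ is prime to $p$, and for each such $i$ we have $d_i\geq m$. Let $k$ be the largest of these degrees, so that $m\leq k\leq D$, and let $F$ be the part of degree $k$ of $\varphi\bmod p$.

Apply the Cauchy--Schwarz inequality to $y_1,\ldots,y_{m-1}$ in turn. This introduces independent copies $y_j'$ and replaces $\varphi$ by its iterated difference with steps $pz_1,\ldots,pz_{m-1}$, where $z_j=y_j-y_j'$. At a point congruent to $u$ modulo $p$, that difference is congruent to $p^{m-1}\partial_{z_1}\cdots\partial_{z_{m-1}}\varphi(u)$ modulo $p^m$. Here $\partial_z$ is the derivative in the direction $z$. Thus
\[ |S|^{2^{m-1}}\leq\EE_z\,\big|\EE_u\,\psi\big(\partial_{z_1}\cdots\partial_{z_{m-1}}\varphi(u)/p\big)\big|. \]
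The inner sum is complete. We difference it $k-m$ more times, with $z_m,\ldots,z_{k-1}$ uniform in $\FF_p^n$. The phase then becomes the linear form $\partial_{z_1}\cdots\partial_{z_{k-1}}F$ plus a constant, so
\[ |S|^{2^{k-1}}\leq\Pr\big(\partial_{z_1}\cdots\partial_{z_{k-1}}F=0\text{ in }\FF_p[x]\big). \]
If $k=1$ then $F\neq0$ and the probability is zero. If $k\geq2$ then the condition defines a cone in $\AA^{n(k-1)}$. For $p>D$, its intersection with the diagonal $z_1=\cdots=z_{k-1}$ is the critical locus of $F$. So the cone has codimension at least $\Brk F\geq R$. The coordinates of the $z_j$ are independent and take each value modulo $p$ with probability at most $1/Y$. Hence~\eqref{sz} bounds the probability by $O(Y^{-R})$.
\end{proof}

\begin{lemma}\label{fibers}
Let $h$ be as in Lemma~\ref{expsum} and put $\Lambda=d_1+\cdots+d_s$. If $0<\theta\leq1/3$ and $R\geq2^DsD/\theta$, then uniformly in $c\in\ZZ^s$ we have
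\[ \#\{\,x\in[P]^n\mid h(x)=c\,\}\ll P^{n-(1-\theta)\Lambda}. \]
\end{lemma}

\begin{proof}
Let $P$ be large, choose a prime $p$ between $P^{1-\theta}$ and $2P^{1-\theta}$, and put $Y=\lceil P/p\rceil\asymp P^\theta$. Every $x\in[P]^n$ has the form $u+pw$ with $u\in[p]^n$ and $w\in\{0,\ldots,Y\}^n$. Any $y_2,\ldots,y_D$ with coordinates in $[0,Y/D]$ can be completed to a solution of $y_1+\cdots+y_D=w$. Hence $\Pr(X=x)\gg P^{-n}$. On the other hand, orthogonality of characters and Lemma~\ref{expsum} give
\[ \Pr\big(h_i(X)\equiv c_i\bmod p^{d_i}\text{ for all }i\big)\ll p^{-\Lambda}+Y^{-R/2^{D-1}}\ll P^{-(1-\theta)\Lambda}.\qedhere \]
\end{proof}

\subsection{} We now prove Theorem~\ref{maintheorem}, assuming Theorem~\ref{structure}. We may suppose that $f$ is not constant. Let $v$ be the integer part of the bound in Proposition~\ref{smallvariation}, let $D=v^2+1$, and put
\[ \varepsilon=\min\big\{1-\gamma,\ \lfloor K+\gamma\rfloor+1-K-\gamma\big\}>0. \]
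For $s\geq1$ put $\theta(s)=\varepsilon/(3sD)$ and $R(s)=2^DsD/\theta(s)$. These choices depend only on $K$ and $\gamma$. Theorem~\ref{structure} gives a regular sequence $h$ of length $s\leq M(K,\gamma)$ and rank at least $R(s)$, together with polynomials $G_j$ over $\QQ$ such that $f_j=G_j(h)$. A subsequence of a regular sequence of forms is again regular. So it suffices to show that no $G_j$ involves a form of degree greater than $K+\gamma$.

Suppose, after renumbering, that $G_1$ involves $h_1$ and that $d_1>K+\gamma$. Then $d_1\geq K+\gamma+\varepsilon$. A point $c\in h(A)$ satisfies $c_i\ll P^{d_i}$ and $G_1(c)\in f_1(A)$. Regard $G_1$ as a polynomial in its first variable. Its leading coefficient vanishes at $O(P^{\Lambda-1})$ of the points $c$ in this range. Elsewhere, $c_2,\ldots,c_s$ and $G_1(c)$ determine $c_1$ up to $O(1)$ choices. Hence
\[ \#h(A)\ll P^{\Lambda-1}+P^{\Lambda-d_1+K+o(1)}\ll P^{\Lambda-\gamma-\varepsilon+o(1)}. \]
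Since $\theta(s)\Lambda\leq\varepsilon/3$, Lemma~\ref{fibers} gives $\#A\ll P^{n-\gamma-2\varepsilon/3+o(1)}$. This contradicts~\eqref{hypothesis}. \qed

\section{The structure of maps of small variation}\label{sect:structure}

\subsection{} It remains to prove Theorem~\ref{structure}. We use the following version of the Grauert--M\"ulich theorem. See~\cite[Ch.\,II, Thm.\,2.1.4]{oss} for vector bundles and~\cite[Prop.\,3.1]{prt} for torsion-free sheaves.

\begin{theorem}\label{gm}
Let $\cE$ be a torsion-free coherent sheaf on $\PP^n_\CC$ whose restriction to a general line is $\bigoplus_i\cO(-a_i)$, with $a_1\leq a_2\leq\cdots$. If $a_{j+1}\geq a_j+2$, then $\cE$ has a subsheaf of rank $j$ and degree $-(a_1+\cdots+a_j)$.
\end{theorem}

The next lemma removes the degree of $f$ from the problem.

\begin{lemma}\label{pfaff}
Let $f\in\QQ[x]^r$ and $v=v(f)$. There is a subspace $V\subseteq\QQ(x)^n$ of codimension at most $v$ on which $df_1,\ldots,df_r$ vanish, such that both $V$ and its annihilator have a basis of polynomial vectors of degree at most $v^2$.
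\end{lemma}

\begin{proof}
If $v=0$ take $V=\QQ(x)^n$, and if $v=n$ take $V=0$. So assume that $0<v<n$. Let $d$ be the largest degree of the $f_j$. The homogenized Jacobian matrix defines a map $\cO^n\to\cO(d-1)^r$ on $\PP^n_\CC$. Let $\cE$ be its kernel, of rank $\rho\leq n$.

The quotient $\cO^n/\cE$ is torsion-free, so it is locally free along a general line $\ell$. Hence $\cE|_\ell$ is a subbundle of $\cO_\ell^n$. It is contained in the kernel of the restricted matrix and has the same rank, so it equals that kernel. Write
\[ \cE|_\ell=\cO(-a_1)\oplus\cdots\oplus\cO(-a_\rho),\qquad0\leq a_1\leq\cdots\leq a_\rho. \]
If $\ell$ is the line $a+tb$, then the global sections of $\cE|_\ell$ form the space $W(a,b)$. So exactly $n-v$ of the $a_i$ are zero.

Let $j$ be the first index with $a_{j+1}\geq a_j+2$, or $j=\rho$ if there is none. Then $j\geq n-v$ and
\[ \delta:=a_1+\cdots+a_j\leq1+2+\cdots+v\leq v^2. \]
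There is a subsheaf $\cE'\subseteq\cE$ of rank $j$ and degree $-\delta$: use Theorem~\ref{gm} if $j<\rho$, and take $\cE$ itself otherwise. Its determinant gives a non-zero map $\cO(-\delta)\to\bigwedge^j\cO^n$. Thus the generic fiber $V'\subseteq\CC(x)^n$ of $\cE'$ has Pl\"ucker coordinates that are polynomials of degree at most $\delta$.

The space $V'$ does not depend on the choice of $\cE'$. Indeed, up to scaling there is only one non-zero map $\cO_\ell(-\delta)\to\bigwedge^j\cE|_\ell$, namely the one belonging to the first $j$ summands. As $\cE$ is defined over $\QQ$, it follows that $V'$ is stable under all automorphisms of $\CC$. So $V'$ comes from a subspace $V\subseteq\QQ(x)^n$, whose coprime Pl\"ucker coordinates lie in $\QQ[x]$ and have degree at most $\delta$. By Cramer's rule, $V$ and its annihilator have bases whose non-zero entries are such coordinates, up to sign.
\end{proof}

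\subsection{} So the $df_j$ lie in the span of a few polynomial $1$-forms of small degree. We want to make these exact. Say that $\eta=\sum a_i\,dx_i$ has \emph{weight} $w\geq1$ if the $a_i\in\QQ[x]$ are forms of degree $w-1$. To $\eta$ we attach
\[ \Theta_\eta(x,y,z)=(d\eta)_x(y,z)=\sum_{i,j}\Big(\frac{\partial a_j}{\partial x_i}-\frac{\partial a_i}{\partial x_j}\Big)y_iz_j, \]
which is a form of degree $w$ in $3n$ variables, and is zero if $w=1$.

\begin{lemma}\label{lowrank}
Let $h_1,\ldots,h_s,g\in\QQ[x]$ and let $\eta_1,\ldots,\eta_k$ be $1$-forms, each of some weight. Suppose that
\begin{equation}\label{relation}
 dg=\sum_{i=1}^s\alpha_i\,dh_i+\sum_{i=1}^k\beta_i\,\eta_i,\qquad\alpha_i,\beta_i\in\QQ(x),
\end{equation}
with the $\beta_i$ not all zero. Then there is a non-trivial $\QQ$-linear combination $\eta$ of those $\eta_i$ that have one particular weight, such that $\Brk\Theta_\eta\leq6(s+k)$.
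\end{lemma}

\begin{proof}
Differentiating~\eqref{relation} gives
\[ \sum\beta_i\,d\eta_i=-\sum d\alpha_i\wedge dh_i-\sum d\beta_i\wedge\eta_i. \]
So the left-hand side has rank at most $2(s+k)$ at each point of the open set where all $\alpha_i$ and $\beta_i$ are regular. Choose a rational point of this set at which $\beta=(\beta_1,\ldots,\beta_k)$ takes a value $\lambda\in\QQ^k\setminus\{0\}$. Put
\[ \omega=\sum\lambda_i\,d\eta_i,\qquad\Theta(x,y,z)=\omega_x(y,z)=\sum\lambda_i\Theta_{\eta_i}(x,y,z). \]
The locus $\beta=\lambda$ contains a smooth irreducible locally closed subvariety $X\subseteq\CC^n$ of codimension at most $k$ on which $\omega$ has constant rank, at most $2(s+k)$. Then
\[ X'=\{\,(x,y,z)\mid x\in X,\ y,z\in\ker\omega_x\,\} \]
is a vector bundle over $X$, of codimension at most $k+4(s+k)$ in $\CC^{3n}$.

On $X'$ the polynomial $\Theta$ vanishes, and so do its partial derivatives in $y$ and $z$. As $X'\to X$ is a submersion, the differential of $\Theta$ in $x$ annihilates the tangent space of $X$. It is therefore a section over $X'$ of the pulled back conormal bundle of $X$. This bundle has rank at most $k$, and the section vanishes at $y=z=0$. Hence the critical locus of $\Theta$ has codimension at most $2k+4(s+k)\leq6(s+k)$.

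Let $w$ be the largest weight of an $\eta_i$ with $\lambda_i\neq0$, and let $\eta$ be the part of weight $w$ of $\sum\lambda_i\eta_i$. If $w=1$ then $\Theta_\eta=0$. Otherwise the partial derivatives of $\Theta$ have degree at most $w-1$, and their parts of degree $w-1$ are the partial derivatives of $\Theta_\eta$. Taking the projective closure and intersecting with the hyperplane at infinity, we see that the critical locus of $\Theta_\eta$ has dimension at least that of $\Theta$.
\end{proof}

\begin{lemma}\label{exact}
Let $\eta$ have weight $w$. Then $\eta$ lies in the $\QQ[x]$-span of $dh$, for a form $h\in\QQ[x]$ of degree $w$, and of a number of $1$-forms of weight less than $w$. That number is bounded in terms of $w$ and $\Brk\Theta_\eta$.
\end{lemma}

\begin{proof}
Identify a $1$-form $\sum a_i\,dx_i$ with the polynomial $\sum a_i(x)z_i$, so that its weight is its total degree. For $\eta=\sum a_i\,dx_i$ put $h=\sum a_ix_i$. Euler's identity gives
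\[ \Theta_\eta(x,x,z)=w\eta-dh. \]
This settles the case $w=1$. For $w\geq2$, use Theorem~\ref{strength} to write $\Theta_\eta=\sum_{l\leq c}G_lH_l$ with $c\leq C_w\Brk\Theta_\eta$. Substitute $y=x$ and take the part that is linear in $z$. We find
\[ w\eta-dh=\sum_{l\leq c}\big(G_l^0H_l^1+H_l^0G_l^1\big), \]
where a superscript indicates the component of that degree in $z$. The $G_l^1$ and $H_l^1$ are $1$-forms of weight less than $w$.
\end{proof}

\subsection{} We can now prove Theorem~\ref{structure}. Put $D=v^2+1$. By Lemma~\ref{pfaff} the $df_j$ lie in the $\QQ(x)$-span of at most $v$ polynomial $1$-forms with coefficients of degree at most $v^2$. Splitting these into homogeneous components gives at most $vD$ forms $\eta_i$ of weight at most $D$.

We maintain a list $h_1,\ldots,h_s,\eta_1,\ldots,\eta_k$, initially with $s=0$, such that every $df_j$ lies in the $\QQ(x)$-span of the $dh_i$ and the $\eta_i$. Suppose that some $df_j$ is not in the span of the $dh_i$ alone. Then Lemma~\ref{lowrank} provides a combination $\eta$, of weight $w$ say, with $\Brk\Theta_\eta\leq6(s+k)$. Remove one $\eta_i$ that occurs in $\eta$ with a non-zero coefficient. In its place insert the form $h$ and the $1$-forms of lower weight from Lemma~\ref{exact}. The span does not shrink.

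For the purposes of Section~\ref{descent}, give the $h_i$ weight $0$. Then the process stops with a list whose length is bounded in terms of $v$. At that point every $df_j$ is in the span of $dh_1,\ldots,dh_s$, and the $h_i$ have degree at most $D$. By the Jacobian criterion, every $f_j$ is algebraic over $\QQ(h_1,\ldots,h_s)$.

Finally apply Lemma~\ref{regularize} to the $h_i$, with the function $\max\{R(\cdot),R_0(\cdot,D)\}$. The resulting tuple $h'$ has length bounded in terms of $v$ and $R$, and the $f_j$ are algebraic over $\QQ(h')$. By Lemma~\ref{closed}, $h'$ is a regular sequence and $f_j\in\QQ[h']$ for all $j$. \qed

\section{Mean values of exponential sums and non-singular forms}\label{sect:applications}

\subsection{} We prove Corollary~\ref{meanvalue}. Let $A$ be the union of the fibers of $f$ in $[P]^n$ that have more than $P^{n-k}$ points, and let $B$ be its complement. Then $\#f(A)\leq P^k$. Suppose that $\#A>P^{n-1+\varepsilon}$ for infinitely many $P$. Then Theorem~\ref{maintheorem}, with $K=k$ and $\gamma=1-\varepsilon$, expresses $f$ through at most $M(k,1-\varepsilon)$ forms of degree less than $k+1$, which we have excluded. So $B$ omits at most $P^{n-1+\varepsilon}$ points when $P$ is large.

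By orthogonality, the sum in the corollary equals
\[ P^{-2n}\sum_{x,x'\in B}\#\{\,N\leq P^k\ :\ N\text{ divides }f(x)-f(x')\,\}. \]
There are at most $P^{2n-k}$ pairs with $f(x)=f(x')$, and together they contribute at most $1$. The other pairs contribute $O(P^\varepsilon)$ by the divisor bound. \qed

\subsection{} We prove Corollary~\ref{nonsingular}. Suppose that $\#f([P]^n)<P^K$ for infinitely many $P$. Proposition~\ref{smallvariation}, with $\gamma=0$, gives $v(f)\leq K^2<n$. So the space $V$ in Lemma~\ref{pfaff} is non-zero, and there is a non-trivial relation
\[ \sum_{i=1}^nu_i\,\frac{\partial f}{\partial x_i}=0,\qquad u_i\in\QQ[x],\quad\deg u_i\leq K^4<d-1. \]
But $f$ is non-singular, so its partial derivatives form a regular sequence. Their relations are generated by the Koszul relations, which have degree $d-1$. This is a contradiction. \qed

\end{document}
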